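\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\D}{\mathsf{D}}
\newcommand{\Db}{\mathsf{D}^{\mathsf{b}}}
\newcommand{\Dsg}{\mathsf{D}_{\mathsf{sg}}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\lotimes}{\otimes^{\mathrm{L}}}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\level}{level}
\DeclareMathOperator{\stmod}{stmod}
\DeclareMathOperator{\thick}{thick}

\title{Singularity thresholds for Rouquier dimension}
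\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Rouquier dimension, level, ghost maps, complete intersections, log canonical threshold, Frobenius splitting, singularity categories, group algebras}
\subjclass[2020]{18G80 (primary), 13D09, 13A35, 14B05, 20C20}

\begin{document}

\begin{abstract}
This paper relates the Rouquier dimension of a complete intersection to the thresholds that measure its singularities.
For $c$ equations in $n$ variables with log canonical threshold $\lambda$, the bounded derived category has dimension at most $n+c-\lceil 2\lambda\rceil$ in all sufficiently large characteristics.
Equality holds when $\lambda\leq 1$ or $\lambda>c-\frac12$, and hence for every hypersurface.
The upper bound comes from Frobenius splittings, and the lower bounds, which hold in any characteristic, from ghost maps.
As an application, the derived category of a finite group of $p$-rank $r$ has dimension at least $2r-\lceil 2r/p\rceil$.
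\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Rouquier dimension counts the cones needed to build a triangulated category from a single object. For the bounded derived category of a regular local ring it is the Krull dimension. For a singular ring it can be larger, and it is natural to ask which feature of the singularity accounts for the excess. We show that for complete intersections the excess is controlled by the log canonical threshold.

Throughout, $k$ is a field, $(Q,\fm)$ is the localization of $k[x_1,\ldots,x_n]$ at the origin, and $R=Q/I$ for an ideal $I\subseteq\fm$ generated by a regular sequence of length $c\geq1$. We write $\Db(R)$ for the bounded derived category of finitely generated $R$-modules and $\Dsg(R)$ for the singularity category.

The known bounds are far apart. Using regular sequences of cohomological operators, Kekkou, Letz and Stephan \cite{KLS25} showed that $\dim\Db(R)$ is at least the codimension, improving \cite{BIKO10}. It is also at least the Krull dimension; see \cite{Let25,Mif26}. The upper bounds for isolated singularities in \cite{BFK12,DT15} involve the Loewy length of the quotient by the Jacobian ideal, so they are unbounded for fixed $n$ and $c$. Exact values are known in special cases, such as rings of finite Cohen--Macaulay type; see \cite[Section~3]{Mif26}.

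\begin{introthm}\label{intro:lct}
Let $f_1,\ldots,f_c\in\mathbb{Z}[x_1,\ldots,x_n]$ vanish at the origin and form a regular sequence there over $\mathbb{Q}$. Let $\lambda$ be the log canonical threshold at the origin of the ideal they generate. For every algebraically closed field $k$ of sufficiently large characteristic, the ring $R=Q/(f_1,\ldots,f_c)$ satisfies
\begin{equation*}
\dim\Dsg(R)+1\leq\dim\Db(R)\leq n+c-\lceil2\lambda\rceil\,.
\end{equation*}
The second inequality is an equality if $\lambda\leq1$ or $\lambda>c-\frac12$. In particular, for a hypersurface one has
\begin{equation*}
\dim\Db(R)=\begin{cases}\dim R&\text{if }\lambda>\frac12\\ \dim R+1&\text{if }\lambda\leq\frac12\,.\end{cases}
\end{equation*}
\end{introthm}

This is proved in Section~\ref{sec:lct}. The singularity need not be isolated, reduced or graded. Since $\lambda\leq c$, the bound can be read as $\dim R+\lfloor2(c-\lambda)\rfloor$, where $c-\lambda$ measures the failure of log canonicity. For a hypersurface $f=0$, the condition $\lambda>\frac12$ says that the double cover $u^2=f$ has rational singularities.

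The upper bound is deduced from a statement that holds in every prime characteristic.

\begin{introthm}\label{intro:upper}
Let $k$ be perfect of characteristic $p>0$, let $g_1,\ldots,g_c$ generate $I$, and let $0\leq m<c$. If $X=Q/(g_1,\ldots,g_m)$ is strongly $F$-regular, then
\begin{equation*}
\dim\Db(R)\leq n+c-2m-1\,.
\end{equation*}
If the pair $(X,g_{m+1}^{1/2})$ is strongly $F$-regular, then $\dim\Db(R)\leq n+c-2m-2$.
\end{introthm}

We prove this result in Section~\ref{sec:upper}. Frobenius pushforwards generate the bounded derived category by \cite{BILMP23}; here we use them to compare $R$ with a truncated polynomial ring $k[z_1,\ldots,z_n]/(z_1^q,\ldots,z_c^q)$. The comparison goes through the Noether different, as in the work on annihilation of cohomology \cite{IT16}. A Frobenius splitting removes the different, and it allows us to insert further powers of the $z_i$. Each factor $z_i^{q-1}$ saves two cones, and a factor $z_i^{\lceil q/2\rceil}$ saves one. This is the origin of the term $2\lambda$.

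The lower bound has the same shape and needs no assumption on the field. For a local homomorphism of $k$-algebras $Q\to S=k[\![w_1,\ldots,w_n]\!]$ we set $\Jac=\det(\partial x_i/\partial w_j)\in S$.

\begin{introthm}\label{intro:lower}
Let $Q\to S$ be as above, let $f_1,\ldots,f_c$ generate $I$, and let $0\leq m\leq c$. Assume that $f_1,\ldots,f_m,u_1,\ldots,u_h$ is a regular sequence in $S$ with
\begin{equation*}
IS\subseteq(f_1,\ldots,f_m)+(u_1,\ldots,u_h)^2\quad\text{and}\quad\Jac\notin(f_1,\ldots,f_m,u_1,\ldots,u_h)\,.
\end{equation*}
Then $\dim\Db(R)\geq n+c-2m-h$. If $m<c$, then $\dim\Dsg(R)\geq n+c-2m-h-1$.
\end{introthm}

This is established in Section~\ref{sec:lower}. The proof composes the ghost maps that come from cohomological operators with ghost maps that come from a family of modules, an idea due to Oppermann \cite{Opp09}. We construct both kinds with the Koszul object technique of \cite{Let25,Mif26}. The Jacobian decides whether the composition is non-zero.

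As an application, let $k$ have characteristic $p$ and let $G$ be a finite group of $p$-rank $r$. We show that $\dim\Db(kG)\geq 2r-\lceil2r/p\rceil$. For odd $p$ this raises the bound $r$ from \cite{KLS25} by $\lfloor r(1-2/p)\rfloor$.

We do not prove the upper bound in characteristic zero. Nor do we prove equality in general for $1<\lambda\leq c-\frac12$, although it holds in that range for the truncated polynomial rings of Section~\ref{sec:examples}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Level and ghost maps}

\subsection{Level}

Let $G$ be an object of a triangulated category $\mathsf{T}$. We write $\thick^1(G)$ for the class of summands of finite direct sums of (de)suspensions of $G$. For $\ell\geq2$, the class $\thick^{\ell}(G)$ consists of the summands of extensions of an object of $\thick^{\ell-1}(G)$ by one of $\thick^1(G)$, and $\thick^0(G)=0$. The \emph{level} $\level^G(M)$ is the least $\ell$ with $M\in\thick^\ell(G)$. The \emph{Rouquier dimension} $\dim\mathsf{T}$ is the least $\ell\geq-1$ such that $\mathsf{T}=\thick^{\ell+1}(G)$ for some $G$; see \cite{Rou08}.

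\subsection{Ghost lemma}\label{ghost}

A morphism is \emph{$G$-ghost} if $\Hom^*(G,-)$ sends it to zero, and \emph{$G$-coghost} if $\Hom^*(-,G)$ does. A composition of $\ell$ $G$-ghost maps that starts in $\thick^\ell(G)$ is zero, and dually for coghost maps. More generally, suppose each of $\ell$ composable natural transformations of cohomological functors vanishes on all suspensions of $G$. Then their composition vanishes on $\thick^\ell(G)$; see \cite[Lemma~4.11]{Rou08}.

We also use the converse coghost lemma \cite[Theorem~24]{OS12}. It states that for a commutative noetherian ring $A$ and $G,M\in\Db(A)$, one has $\level^G(M)\leq\ell$ as soon as every composition of $\ell$ $G$-coghost maps in $\Db(A)$ that ends at $M$ is zero.

\subsection{Infinite direct sums}

Let $\D(A)$ be the derived category of all $A$-modules. We define $\Add^\ell(G)\subseteq\D(A)$ in the same way as $\thick^\ell(G)$, but allow arbitrary direct sums.

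\begin{lemma}\label{big_to_small}
Let $A$ be a commutative noetherian ring and $G,M\in\Db(A)$. If the identity of $M$ factors through an object of $\Add^\ell(G)$, then $\level^G(M)\leq\ell$.
\end{lemma}
\begin{proof}
We may assume $G$ is a bounded complex. For any sets $J_i$, the direct sum of the complexes $\Sigma^iG^{(J_i)}$ over $i\in\mathbb{Z}$ then equals their product. Each $N\in\Db(A)$ has a resolution by finitely generated projective modules, and so
\begin{equation*}
\Hom\Big(N,\bigoplus_i\Sigma^iG^{(J_i)}\Big)\cong\prod_i\Hom(N,\Sigma^iG)^{(J_i)}\,.
\end{equation*}
Thus a $G$-coghost map in $\Db(A)$ is coghost for every object of $\Add^1(G)$. By the coghost lemma, any composition of $\ell$ such maps that ends at $M$ is zero. Now apply the converse coghost lemma.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Truncated polynomial rings}

In this section $k$ is any field and $q\geq2$. We set $\Lambda=k[z]/(z^q)$ and $\Lambda_i=k[z]/(z^i)$ for $1\leq i\leq q$. Every $\Lambda$-module, finitely generated or not, is a direct sum of copies of the $\Lambda_i$. Unadorned tensor products are taken over $k$.

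\subsection{Resolving the diagonal}\label{auslander}

There is an exact sequence of $\Lambda$-bimodules
\begin{equation*}
0\to K_2\to K_1\to K_0\to\Lambda\to0
\end{equation*}
in which each $K_i$ is a finite direct sum of bimodules $\Lambda_a\otimes\Lambda_b$. Indeed, the Auslander algebra $\Gamma=\End_\Lambda(\bigoplus_i\Lambda_i)$ has global dimension two, and $\Gamma/\operatorname{rad}\Gamma\cong k^q$. So its minimal projective bimodule resolution has length two; see \cite[1.5]{Hap89}. Multiply this resolution on both sides by the idempotent of the summand $\Lambda$. Tensor products of Auslander algebras were used for upper bounds in \cite{BO08}.

\subsection{Half powers}

Set $s=\lfloor q/2\rfloor$ and $C'=\Lambda_s\otimes\Lambda_s=k[v,w]/(v^s,w^s)$. Let $T$ be the complex of $\Lambda$-bimodules
\begin{equation*}
T=(C'\xrightarrow{\,w-v\,}C')
\end{equation*}
in homological degrees $1$ and $0$. It represents $\Lambda_s\lotimes_{k[z]}\Lambda_s$.

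\begin{lemma}\label{half}
\begin{enumerate}
\item Multiplication by $z^{\lceil q/2\rceil}$ on $\Lambda$ factors through $T$ in the derived category of $\Lambda$-bimodules.
\item For every $N\in\D(\Lambda)$, the complex $T\lotimes_\Lambda N$ is a direct sum of (de)suspensions of the complexes $\Lambda_s\xrightarrow{z^i}\Lambda_s$ with $1\leq i\leq s$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Multiplication by $z^{q-s}$ factors as $\Lambda\to\Lambda_s\to\Lambda$. Hence it is enough to find a section of $T\to\mathrm{H}_0(T)=\Lambda_s$ in the derived category of $C=k[v,w]/(v^s,w^q)$. Set $h=\sum_{i+j=q-1}v^iw^j$. In $k[v,w]/(v^s)$ one has $(w-v)h=w^q$, and both factors are monic in $w$. Therefore
\begin{equation*}
\cdots\to C\xrightarrow{w-v}C\xrightarrow{h}C\xrightarrow{w-v}C
\end{equation*}
is a free resolution of $\Lambda_s$. Since $q-1\geq2s-1$, the element $h$ maps to zero in $C'$. So the projections $C\to C'$ in degrees $0$ and $1$ form a chain map to $T$, and this is the desired section.

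(2) We have $T\lotimes_\Lambda N\cong\Lambda_s\lotimes_{k[z]}N'$ with $N'=\Lambda_s\lotimes_\Lambda N$. As $k[z]$ is hereditary, $N'$ is isomorphic in $\D(k[z])$ to the direct sum of its shifted homology modules. These are annihilated by $z^s$, and so are direct sums of copies of $\Lambda_1,\ldots,\Lambda_s$.
\end{proof}

\subsection{Factorization of monomials}

\begin{proposition}\label{model}
Let $0\leq m<c\leq n$ and $\epsilon\in\{0,1\}$. Set
\begin{equation*}
A=k[z_1,\ldots,z_n]/(z_1^q,\ldots,z_c^q)\quad\text{and}\quad\sigma=(z_1\cdots z_m)^{q-1}z_{m+1}^{\epsilon\lceil q/2\rceil}\,.
\end{equation*}
There exists $G\in\Db(A)$ such that, for every $N\in\D(A)$, multiplication by $\sigma$ on $N$ factors through an object of $\Add^{n+c-2m-\epsilon}(G)$.
\end{proposition}
\begin{proof}
Write $A=B\otimes\Lambda$, where $\Lambda$ corresponds to $z_{m+1}$ and $B$ to the other variables. Let $K$ be the tensor product of the following complexes of bimodules:
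\begin{enumerate}
\item $k$, for each of $z_1,\ldots,z_m$;
\item the resolution from Section~\ref{auslander}, for each of $z_{m+2},\ldots,z_c$; and
\item the Koszul resolution $k[z]\otimes k[z]\to k[z]\otimes k[z]$, for each of $z_{c+1},\ldots,z_n$.
\end{enumerate}
Then $K$ resolves the $B$-bimodule $\bar B=B/(z_1,\ldots,z_m)$. It is concentrated in degrees $0$ to
\begin{equation*}
\ell=2(c-m-1)+(n-c)=n+c-2m-2\,,
\end{equation*}
and each $K_i$ is a finite direct sum of bimodules $U\otimes U'$ with $U$ and $U'$ cyclic. Let $V$ be the direct sum of the finitely many modules $U$ that occur.

We may assume $N$ is semifree over $A$, and hence over $B$. Multiplication by $(z_1\cdots z_m)^{q-1}$ on $N$ factors through $\bar B\otimes_BN$, which is quasi-isomorphic to $F=K\otimes_BN$. The complex $F$ is the totalization of a double complex with rows
\begin{equation*}
C_i=K_i\otimes_BN=\bigoplus U\otimes(U'\otimes_BN)\quad\text{for }0\leq i\leq\ell\,.
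\end{equation*}
Here $B$ acts on $U$, and $U'\otimes_BN$ is a complex of $\Lambda$-modules.

Let $\epsilon=0$. We write $Z_i\subseteq C_i$ for the cycles of the row $C_i$, and filter $F$ by the subcomplexes
\begin{equation*}
F_j=C_0\oplus\cdots\oplus C_{j-1}\oplus Z_j\quad\text{for }0\leq j\leq\ell+1\,,
\end{equation*}
where $Z_{\ell+1}=0$. The differential of $F$ maps $F_j$ into $F_{j-1}$. So the quotient $F_j/F_{j-1}=Z_j\oplus C_{j-1}/Z_{j-1}$ has zero differential. Its terms are direct sums of modules $U\otimes W$ for $\Lambda$-modules $W$. Thus $F\in\Add^{\ell+2}(G)$ for $G=V\otimes\bigoplus_i\Lambda_i$.

Let $\epsilon=1$. By Lemma~\ref{half}(1), multiplication by $z_{m+1}^{\lceil q/2\rceil}$ on $F$ factors through $T\lotimes_\Lambda F$. This object is an iterated extension of shifts of the $\ell+1$ complexes
\begin{equation*}
T\lotimes_\Lambda C_i=\bigoplus U\otimes\big(T\lotimes_\Lambda(U'\otimes_BN)\big)\,.
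\end{equation*}
By Lemma~\ref{half}(2), each of them lies in $\Add^1(G)$ for $G=V\otimes\bigoplus_i(\Lambda_s\xrightarrow{z^i}\Lambda_s)$. Hence $T\lotimes_\Lambda F\in\Add^{\ell+1}(G)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Upper bound from Frobenius splittings}\label{sec:upper}

In this section $k$ is perfect of characteristic $p>0$, and $q$ denotes a power of $p$.

\subsection{Strongly $F$-regular pairs}\label{fedder}

Let $X=Q/(g_1,\ldots,g_m)$ for a regular sequence $g_1,\ldots,g_m$. Let $g\in Q$ be non-zero in $X$, and let $t\geq0$. The pair $(X,g^t)$ is \emph{strongly $F$-regular} if $X$ is a domain and for every non-zero $a\in X$ there is a $q$ such that the map
\begin{equation*}
X\to X^{1/q}\,,\quad1\mapsto(ag^{\lceil tq\rceil})^{1/q}
\end{equation*}
splits as a map of $X$-modules. For $t=0$ this is strong $F$-regularity of $X$. By Fedder's criterion \cite{Fed83}, the map splits if and only if
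\begin{equation*}
a\,g^{\lceil tq\rceil}(g_1\cdots g_m)^{q-1}\notin\fm^{[q]}\,,
\end{equation*}
where $a$ is lifted to $Q$ and $\fm^{[q]}=(x_1^q,\ldots,x_n^q)$.

\subsection{Separating parameters}

\begin{lemma}\label{separating}
Let $g_1,\ldots,g_n$ be a system of parameters of $Q$ such that $X=Q/(g_1,\ldots,g_m)$ is a domain. There are unit multiples $y_i$ of the $g_i$, with $y_i=g_i$ for $i\leq m$, such that $\det(\partial y_i/\partial x_j)$ is non-zero in $X$.
\end{lemma}
\begin{proof}
Let $L$ be the fraction field of $X$. The space $\Omega_{Q/k}\otimes_QL$ has basis $dx_1,\ldots,dx_n$. Its quotient by $dg_1,\ldots,dg_m$ is $\Omega_{L/k}$, which has dimension $n-m$ because $k$ is perfect. So $dg_1,\ldots,dg_m$ are linearly independent.

Let $m<i\leq n$, and assume $dy_1,\ldots,dy_{i-1}$ are linearly independent. Choose $x_j$ with $dx_j$ outside their span. Since $g_i\neq0$ in $L$ and
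\begin{equation*}
d\big((1+x_j)g_i\big)=(1+x_j)\,dg_i+g_i\,dx_j\,,
\end{equation*}
one of $g_i$ and $(1+x_j)g_i$ has its differential outside the span. Take this element as $y_i$.
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem~\ref{intro:upper}]
Set $\epsilon=1$ if $(X,g_{m+1}^{1/2})$ is strongly $F$-regular, and $\epsilon=0$ otherwise. Extend $g_1,\ldots,g_c$ to a system of parameters, and choose $y_1,\ldots,y_n$ as in Lemma~\ref{separating}. Then $I=(y_1,\ldots,y_c)$. Let $J=\det(\partial y_i/\partial x_j)$. We apply Section~\ref{fedder} to a multiple of $J$ that lies in $\fm$ and is non-zero in $X$. This yields $q>1$ with
\begin{equation}\label{eq:fedder}
J\,(y_1\cdots y_m)^{q-1}y_{m+1}^{\epsilon\lceil q/2\rceil}\notin\fm^{[q]}\,.
\end{equation}

Set $Q'=Q^{1/q}$ and $R'=Q'/IQ'$. These are finite free over $Q$ and $R$, respectively. The elements $z_i=y_i^{1/q}$ form a system of parameters of the regular local ring $Q'$, so $Q'$ is flat over $k[z_1,\ldots,z_n]$. Hence $R'$ is flat over
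\begin{equation*}
A=k[z_1,\ldots,z_n]/(z_1^q,\ldots,z_c^q)\,.
\end{equation*}
Let $\sigma\in A$ and $G\in\Db(A)$ be as in Proposition~\ref{model}. By flatness, $G'=R'\otimes_AG$ lies in $\Db(R)$. We show in three steps that
\begin{equation*}
\level^{G'}(M)\leq n+c-2m-\epsilon\quad\text{for all }M\in\Db(R)\,.
\end{equation*}
Set $N=R'\otimes_RM$.

\smallskip\noindent\emph{Step 1. The identity of $M$ factors through multiplication by $J^{1/q}\sigma$ on $N$.}

By \eqref{eq:fedder}, the element $J^{1/q}\sigma$ does not lie in $\fm Q'$. So it is part of a $Q$-basis of $Q'$, and there is an $R$-linear map $\psi\colon R'\to R$ with $\psi(J^{1/q}\sigma)=1$. The composition
\begin{equation*}
M\to N\xrightarrow{J^{1/q}\sigma}N\xrightarrow{\psi\otimes1}M
\end{equation*}
is the identity.

\smallskip\noindent\emph{Step 2. Multiplication by $J^{1/q}\sigma$ on $N$ factors through $1\otimes\sigma$ on $R'\otimes_AN$.}

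Let $x_j'=x_j^{1/q}$. The kernel of the multiplication map $\mu\colon Q'\otimes_kQ'\to Q'$ is generated by the elements $x_j'\otimes1-1\otimes x_j'$. So we can write
\begin{equation*}
z_i\otimes1-1\otimes z_i=\sum_jb_{ij}\,(x_j'\otimes1-1\otimes x_j')\quad\text{with}\quad\mu(b_{ij})=\partial z_i/\partial x_j'\,.
\end{equation*}
Let $\delta$ be the image of $\det(b_{ij})$ in $R'\otimes_AR'$. By Cramer's rule, $\delta$ annihilates $r\otimes1-1\otimes r$ for every $r\in R'$, and $\mu(\delta)=J^{1/q}$. Hence $\nu\mapsto\delta\cdot(1\otimes\nu)$ is an $R'$-linear chain map $N\to R'\otimes_AN$. The composition
\begin{equation*}
N\to R'\otimes_AN\xrightarrow{1\otimes\sigma}R'\otimes_AN\xrightarrow{\mu}N
\end{equation*}
is multiplication by $J^{1/q}\sigma$.

\smallskip\noindent\emph{Step 3. The bound on level.}

The functor $R'\otimes_A-\colon\D(A)\to\D(R)$ is exact and preserves direct sums. By Proposition~\ref{model}, the map $1\otimes\sigma$ factors through an object of $\Add^{n+c-2m-\epsilon}(G')$. By the first two steps, so does the identity of $M$. Lemma~\ref{big_to_small} finishes the proof.
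\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lower bound from ghost maps}\label{sec:lower}

In this section $k$ is any field, and $Q\to S=k[\![w_1,\ldots,w_n]\!]$ is a local homomorphism of $k$-algebras.

\subsection{Cohomological operators}\label{operators}

Let $I=(f_1,\ldots,f_c)$ and $X=Q/(f_1,\ldots,f_m)$. The presentation $R=X/(f_{m+1},\ldots,f_c)$ gives an action of $P=k[\chi_{m+1},\ldots,\chi_c]$ on $\D(R)$ by central operators of degree two; see \cite{AS98,AB00}. Let $M$ and $L$ be $R$-modules, and let $F$ be a free resolution of $M$ over $X$. By the Eisenbud--Shamash construction \cite[Section~7]{Eis80}, the $P$-module $\Ext^*_R(M,L)$ is the cohomology of
\begin{equation}\label{eq:shamash}
\Hom_X(F,L)\otimes_kP\quad\text{with differential}\quad\sum_\alpha s_\alpha^*\otimes\chi^\alpha\,.
\end{equation}
Here $s_0$ is the differential of $F$, and for $\alpha\neq0$ the map $s_\alpha$ raises the homological degree by $2|\alpha|-1$. Setting the $\chi_i$ to zero induces the restriction map to $\Ext_X^*(M,L)$.

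Taking $m=0$ gives Gulliksen's finiteness theorem in the following form. For $G\in\Db(R)$, the module $\Ext_R^*(G,L)$ is noetherian over $S[\chi_1,\ldots,\chi_c]$ if $L$ is a finitely generated $S/IS$-module. It is noetherian over $R[\chi_1,\ldots,\chi_c]$ if $L\in\Db(R)$. Indeed, one reduces by exact triangles to the case of modules, where $F$ can be chosen finite. We use one consequence: for a homogeneous endomorphism of a noetherian graded module, the kernels of its powers stabilize.

\begin{lemma}\label{nontorsion}
Let $M$ be an $R$-module of finite length that has finite projective dimension over $X$. Then $\Ext^*_R(M,M)$ is finitely generated over $P$. If $\theta\in\Ext_R^{n-m}(M,M)$ has non-zero restriction to $X$, then no non-zero element of $P$ annihilates $\theta$.
\end{lemma}
\begin{proof}
The minimal resolution $F$ has length $\operatorname{depth}X=n-m$. So \eqref{eq:shamash}, with $L=M$, is finitely generated over $P$. For $\alpha\neq0$, the map $s_\alpha$ vanishes on $F_{n-m}$. Hence projection onto the top component induces a $P$-linear map
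\begin{equation*}
\Ext^*_R(M,M)\to\Ext_X^{n-m}(M,M)\otimes_kP\,.
\end{equation*}
The target is free over $P$, and the image of $\theta$ is its restriction to $X$.
\end{proof}

\subsection{The Jacobian}

The next statement is a form of the transformation law for residues; compare \cite{Lip87}.

\begin{lemma}\label{jacobian}
Let $M$ be an $S$-module of finite length and $\theta\in\Ext^n_S(M,M)$. If $\theta$ restricts to zero in $\Ext_Q^n(M,M)$, then $\Jac\cdot\theta=0$.
\end{lemma}
\begin{proof}
The Koszul complex of the operators $w_j\otimes1-1\otimes w_j$ on $S\otimes_kM$ is a free resolution of $M$ over $S$. The same holds for the operators $x_i\otimes1-1\otimes x_i$ on $Q\otimes_kM$, over $Q$. With $E=\End_k(M)$ we obtain
\begin{equation*}
\Ext_S^n(M,M)=E\Big/\sum_j[w_j,E]\quad\text{and}\quad\Ext_Q^n(M,M)=E\Big/\sum_i[x_i,E]\,.
\end{equation*}
Write $x_i(w)-x_i(w')=\sum_jb_{ij}(w,w')(w_j-w_j')$ in $k[\![w,w']\!]$. This ring acts on $S\otimes_kM$ and on $E$, since $M$ has finite length. The exterior powers of $(b_{ij})$ give a comparison map between the two resolutions. So the restriction map is induced by $\det(b_{ij})$.

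Since $[x_i,E]\subseteq\sum_j[w_j,E]$, the identity of $E$ induces a map from $\Ext_Q^n(M,M)$ back to $\Ext_S^n(M,M)$. On the latter, $w$ and $w'$ act in the same way. Thus the composition of the two maps is multiplication by $\det(b_{ij}(w,w))=\Jac$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{intro:lower}]
Set $e=n-m-h$ and $L_0=S/(f_1,\ldots,f_m,u_1,\ldots,u_h)$. This is a Cohen--Macaulay ring of dimension $e$, and it is annihilated by $I$. Choose $z_1,\ldots,z_e\in S$ that form a system of parameters of $L_0$. By Krull's intersection theorem there is an $a\geq1$ such that $\Jac$ is non-zero in $L_0/(z_1^a,\ldots,z_e^a)$. We fix $G\in\Db(R)$ and proceed in four steps.

\smallskip\noindent\emph{Step 1. Ghost maps from the parameters.}

Suppose $L_{i-1}$ has been constructed. By Section~\ref{operators}, there is a $b_i\geq0$ such that $z_i^{b_i}$ annihilates all $z_i$-power torsion in $\Ext_R^*(G,L_{i-1})$. Set $L_i=L_{i-1}/z_i^{a+b_i}L_{i-1}$. The composition
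\begin{equation*}
L_i\to\Sigma L_{i-1}\xrightarrow{z_i^{b_i}}\Sigma L_{i-1}
\end{equation*}
with the connecting map is $G$-ghost in $\D(R)$, because the connecting map has $z_i$-power torsion image on $\Ext_R^*(G,-)$. The module $M=L_e$ has finite length. Composing these maps and the projection $L_0\to M$, we obtain an $e$-fold $G$-ghost map
\begin{equation*}
\kappa\colon M\to\Sigma^eL_0\to\Sigma^eM\,.
\end{equation*}

\smallskip\noindent\emph{Step 2. No non-zero element of $P$ annihilates $\kappa$.}

The module $M$ is the quotient of $S$ by the regular sequence
\begin{equation*}
(y_1,\ldots,y_n)=(f_1,\ldots,f_m,u_1,\ldots,u_h,z_1^{a+b_1},\ldots,z_e^{a+b_e})\,.
\end{equation*}
So $\Ext_S^*(M,M)$ is the exterior algebra over $M$ on the classes $\eta_j$ of the extensions
\begin{equation*}
0\to M\to S/(y_1,\ldots,y_j^2,\ldots,y_n)\to M\to0\,.
\end{equation*}
The map $\kappa$ is defined over $S/IS$. Over $S$ it equals $\pm z^b\eta_{m+h+1}\cdots\eta_n$, where $z^b=z_1^{b_1}\cdots z_e^{b_e}$. The assumption on $IS$ shows that the extensions with $m<j\leq m+h$ are also defined over $S/IS$. Hence
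\begin{equation*}
\theta=\eta_{m+1}\cdots\eta_{m+h}\,\kappa
\end{equation*}
defines classes over $R$ and over $S$, and they have the same restriction to $Q$.

Over $S$ we have $\eta_1\cdots\eta_m\theta=\pm z^b\eta_1\cdots\eta_n$. As $z_1,\ldots,z_e$ is regular on $L_0$, the choice of $a$ gives $\Jac\cdot z^b\neq0$ in $M$. By Lemma~\ref{jacobian}, the class $\eta_1\cdots\eta_m\theta$ is non-zero over $Q$. Therefore $\theta\in\Ext_R^{n-m}(M,M)$ is non-zero over $Q$, and hence over $X$.

The module $S/(f_1,\ldots,f_m)\cong S\lotimes_QX$ has finite flat dimension over $X$. So does its quotient $M$ by a regular sequence. Thus Lemma~\ref{nontorsion} applies to $\theta$, and the claim for $\kappa$ follows.

\smallskip\noindent\emph{Step 3. Ghost maps from the operators.}

Set $P_i=k[\chi_{i+1},\ldots,\chi_c]$. For $m\leq i\leq c$ we construct $M_i\in\Db(R)$ and a homogeneous element $\kappa_i\in H_i=\Ext_R^*(M_i,M)$ such that
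\begin{enumerate}
\item $\kappa_i$ is an $(e+i-m)$-fold $G$-ghost map;
\item $H_i$ is finitely generated over $P_i$; and
\item no non-zero element of $P_i$ annihilates $\kappa_i$.
\end{enumerate}
We start with $M_m=M$ and $\kappa_m=\kappa$.

Given $M_{i-1}$, choose $b$ such that $\chi_i^b$ annihilates all $\chi_i$-power torsion in $\Ext_R^*(G,M_{i-1})$. The element $\chi_i^b\kappa_{i-1}$ is non-zero in the localization of $H_{i-1}$ at the prime ideal $(\chi_i)$ of $P_{i-1}$. By Krull's intersection theorem, it remains non-zero in the localization of $H_{i-1}/\chi_i^jH_{i-1}$ for some $j\geq1$. Define $M_i$ by the exact triangle
\begin{equation*}
M_i\to M_{i-1}\xrightarrow{\chi_i^j}\Sigma^{2j}M_{i-1}\to\Sigma M_i\,.
\end{equation*}
The composition of $M_i\to M_{i-1}$ with $\chi_i^b$ is $G$-ghost. Let $\kappa_i$ be its composition with $\kappa_{i-1}$; then (1) holds. The triangle induces an injection $H_{i-1}/\chi_i^jH_{i-1}\to H_i$ that sends $\chi_i^b\kappa_{i-1}$ to $\kappa_i$, which gives (3). It also shows that $H_i$ is finitely generated over $P_{i-1}$ and annihilated by $\chi_i^{2j}$, which gives (2).

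\smallskip\noindent\emph{Step 4. Conclusion.}

The map $\kappa_c$ is a non-zero $t$-fold $G$-ghost map for $t=e+c-m=n+c-2m-h$. By the ghost lemma, $M_c\notin\thick^t(G)$. As $G$ was arbitrary, $\dim\Db(R)\geq t$.

Now let $m<c$. The map $\kappa_{c-1}$ is a composition of $t-1$ $G$-ghost maps between bounded complexes $Y_j$, and no power of $\chi_c$ annihilates it. The cohomological functors $\Ext^*_R(-,Y_j)[\chi_c^{-1}]$ vanish on perfect complexes, so they are defined on $\Dsg(R)$. The induced transformations between them vanish on $G$, while their composition is non-zero on $M_{c-1}$. By Section~\ref{ghost}, the object $M_{c-1}$ does not lie in $\thick^{t-1}(G)$ in $\Dsg(R)$. Hence $\dim\Dsg(R)\geq t-1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The log canonical threshold}\label{sec:lct}

We use the notation of Theorem~\ref{intro:lct}. The first inequality in that theorem is Proposition~\ref{drop} in the appendix. Here we prove the remaining assertions.

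\subsection{Log resolutions}

We work over $\mathbb{Q}$, on a neighborhood of the origin in $\mathbb{A}^n$. Let $\pi\colon Y\to\mathbb{A}^n$ be a log resolution of $I=(f_1,\ldots,f_c)$ that is an isomorphism away from the zero locus of $I$. Write
\begin{equation*}
I\mathcal{O}_Y=\mathcal{O}_Y(-F)\,,\quad F=\sum_iN_iE_i\,,\quad K_{Y/\mathbb{A}^n}=\sum_i(A_i-1)E_i\,.
\end{equation*}
After shrinking the neighborhood, each $\pi(E_i)$ contains the origin. By definition $\lambda=\min_iA_i/N_i$. One has $0<\lambda\leq c$.

\subsection{The upper bound}

Set $m=\lceil\lambda\rceil-1$. Let $\epsilon=1$ if $\lambda>m+\frac12$, and $\epsilon=0$ otherwise. With $t=\epsilon/2$ we have
\begin{equation*}
0\leq m<c\,,\quad m+t<\lambda\quad\text{and}\quad2m+\epsilon+1=\lceil2\lambda\rceil\,.
\end{equation*}
Let $g_1,\ldots,g_c$ be general $\mathbb{Q}$-linear combinations of $f_1,\ldots,f_c$, and let $D_j$ be the divisor of $g_j$. Then $\pi^*D_j=F+H_j$, where the $H_j$ are general members of a base point free linear system. By Bertini's theorem, $\sum E_i+\sum H_j$ has simple normal crossings. For $\Delta=D_1+\cdots+D_m+tD_{m+1}$ we obtain
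\begin{equation*}
\pi^*(K_{\mathbb{A}^n}+\Delta)=K_Y+H_1+\cdots+H_m+tH_{m+1}+\sum_i\big((m+t)N_i-A_i+1\big)E_i\,.
\end{equation*}
The coefficients of the $E_i$ are less than one. Hence $(\mathbb{A}^n,\Delta)$ is dlt, and its log canonical centers are the components of the intersections of $D_1,\ldots,D_m$.

The complete intersection $X=D_1\cap\cdots\cap D_m$ is generically reduced, and so it is reduced. By adjunction for dlt pairs, $X$ is normal and $(X,tD_{m+1}|_X)$ is klt; see \cite[Theorems~4.16 and~4.19]{Kol13}. The reduction of a klt pair is strongly $F$-regular in all sufficiently large characteristics; see \cite{HY03,Tak04}. In large characteristic the $g_j$ also form a regular sequence that generates $I$. Theorem~\ref{intro:upper} now yields
\begin{equation*}
\dim\Db(R)\leq n+c-2m-1-\epsilon=n+c-\lceil2\lambda\rceil\,.
\end{equation*}

\subsection{Equality}\label{equality}

If $\lambda>c-\frac12$, the upper bound is $n-c$. The reverse inequality is Theorem~\ref{intro:lower} for $S=\widehat{Q}$, $m=c$ and $h=0$; see also \cite{Mif26}.

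Let $\lambda\leq1$, and assume $\lambda=A_1/N_1$. Over $\overline{\mathbb{Q}}$, choose a point of $E_1$ above the origin. There are \'etale coordinates $w_1,\ldots,w_n$ at this point with the following properties:
\begin{enumerate}
\item $I$ is generated by a monomial in which $w_1$ has exponent $N_1$; and
\item the Jacobian of $\pi$ is a unit times a monomial in which $w_1$ has exponent $A_1-1$.
\end{enumerate}
These data are defined over the ring of integers of a number field with one integer inverted. So for $k$ algebraically closed of large characteristic, or of characteristic zero, we obtain a homomorphism $Q\to S=k[\![w_1,\ldots,w_n]\!]$ that satisfies (1) and (2).

If $\lambda\leq\frac12$, set $u_1=w_1^{A_1}$. Then $IS\subseteq(u_1^2)$ and $\Jac\notin(u_1)$. Theorem~\ref{intro:lower} with $m=0$ and $h=1$ gives $\dim\Db(R)\geq n+c-1$.

If $\frac12<\lambda\leq1$, renumber the generators so that $f_1$ generates the principal ideal $IS$. Since $A_1-1<N_1$, we have $\Jac\notin(f_1)$. Theorem~\ref{intro:lower} with $m=1$ and $h=0$ gives $\dim\Db(R)\geq n+c-2$.

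For $c=1$ one always has $\lambda\leq1$. This completes the proof of Theorem~\ref{intro:lct}. \qed

\medskip
The second assertion of Theorem~\ref{intro:lower} applies in both of the last two cases, provided $m<c$. This gives the following.

\begin{corollary}\label{cor:sg}
In the setting of Theorem~\ref{intro:lct}, assume that $\lambda\leq\frac12$, or that $\lambda\leq1$ and $c\geq2$. Then $\dim\Dsg(R)=n+c-1-\lceil2\lambda\rceil$. For a hypersurface, $\dim\Dsg(R)=\dim R$ if and only if $\lambda\leq\frac12$. \qed
\end{corollary}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples}\label{sec:examples}

Whenever Theorem~\ref{intro:lct} is applied, the equations have integer coefficients and $k$ is algebraically closed of large characteristic.

\subsection{Hypersurfaces}

\begin{example}
Let $f$ be a form of degree $a$ in $n$ variables with an isolated singularity. Then $\lambda=\min\{1,n/a\}$. So $\Db(Q/(f))$ has dimension $n-1$ for $a<2n$ and dimension $n$ for $a\geq2n$. In particular, the dimension does not grow with the degree, although the Loewy length of the Jacobian ring does.
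\end{example}

\begin{example}
For $f=x_1^{a_1}\cdots x_n^{a_n}$ one has $\lambda=1/\max_ia_i$. So the dimension is $n-1$ if $f$ is squarefree, and $n$ otherwise.
\end{example}

\subsection{Log canonical complete intersections}

A normal complete intersection in characteristic zero is log canonical if and only if $\lambda=c$; see \cite{EM04}. Its reductions therefore satisfy $\dim\Db(R)=\dim R$. This includes the cones over smooth Calabi--Yau complete intersections, which do not have rational singularities.

\subsection{Truncated polynomial rings}

\begin{proposition}\label{truncated}
Let $k$ be a field, $a\geq2$ and $R=k[x_1,\ldots,x_n]/(x_1^a,\ldots,x_n^a)$. Then
\begin{equation*}
\dim\Db(R)\geq2n-\lceil2n/a\rceil\quad\text{and}\quad\dim\Dsg(R)\geq2n-\lceil2n/a\rceil-1\,.
\end{equation*}
Both are equalities if $k$ is algebraically closed and its characteristic is large compared to $a$ and $n$.
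\end{proposition}
\begin{proof}
Divide the variables into blocks of size $a$ and at most one smaller block. On a block $x_1,\ldots,x_b$ we substitute $x_1=w_1$, and $x_i=w_1w_i$ for $2\leq i\leq b$. The equations of this block then generate the ideal $(x_1^a)=(w_1^a)$, and the block contributes the factor $w_1^{b-1}$ to $\Jac$.

If $b>a/2$, we take $x_1^a$ as one of $f_1,\ldots,f_m$. If $b\leq a/2$, which happens for at most one block, we set $u_1=w_1^b$. The chosen elements are powers of distinct variables, and the assumptions of Theorem~\ref{intro:lower} hold. One has $2m+h=\lceil2n/a\rceil$ and $m<n$, which gives the inequalities. The equalities follow from Theorem~\ref{intro:lct}, since $\lambda=n/a$.
\end{proof}

\subsection{Group algebras}

\begin{corollary}
Let $k$ be a field of characteristic $p>0$ and $G$ a finite group of $p$-rank $r\geq1$. Then
\begin{equation*}
\dim\Db(kG)\geq2r-\lceil2r/p\rceil\quad\text{and}\quad\dim\stmod(kG)\geq2r-\lceil2r/p\rceil-1\,.
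\end{equation*}
\end{corollary}
\begin{proof}
We reduce to an elementary abelian subgroup $E$ of rank $r$, as in \cite{KLS25}. Every complex of $kE$-modules is a summand of the restriction of its induction to $G$. So the dimensions for $G$ are at least those for $E$; see \cite[Lemma~3.3]{Rou08}. Now apply Proposition~\ref{truncated} to $kE\cong k[x_1,\ldots,x_r]/(x_1^p,\ldots,x_r^p)$.
\end{proof}

\begin{remark}
We do not show that this bound is attained by $kE$ for all $p$ and $r$. The defining ideal of $kE$ is $\fm^{[p]}$. So Theorem~\ref{intro:upper} applies only with $m=0$ and without the half power, and it gives $\dim\Db(kE)\leq2r-1$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix

\section{Singularity categories}

We compare the dimensions of the two categories in Theorem~\ref{intro:lct}.

\begin{proposition}\label{drop}
Every Gorenstein local ring $R$ satisfies $\dim\Dsg(R)+1\leq\dim\Db(R)$.
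\end{proposition}
\begin{proof}
Let $\mathsf{S}$ be the quotient of the bounded derived category of all $R$-modules by the bounded complexes of projective modules. It is equivalent to the stable category of Gorenstein projective modules. It is compactly generated, and its compact objects are the summands of objects of $\Dsg(R)$; see \cite{Che11}.

Assume $\Db(R)=\thick^{\ell+1}(G)$. A high syzygy of $G$ is maximal Cohen--Macaulay. So there is an $a\geq0$ such that, for every Gorenstein projective module $N$, the map
\begin{equation*}
\Hom_{\D(R)}(\Sigma^iG,N)\to\Hom_{\mathsf{S}}(\Sigma^iG,N)
\end{equation*}
has zero source for $i>a$ and is injective for $i<-a$. Set $b=2a+1$, and let $\eta\colon N\to\Sigma^b\Omega^bN$ be the canonical map to the shifted syzygy. It is invertible in $\mathsf{S}$. By the choice of $b$, composition with $\eta$ annihilates every map $\Sigma^iG\to N$ in $\D(R)$ that vanishes in $\mathsf{S}$.

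Suppose that some maximal Cohen--Macaulay module $M$ does not lie in $\thick^\ell(G)$ in $\Dsg(R)$. By compactness, it does not lie in $\Add^\ell(G)$ in $\mathsf{S}$; see \cite[Proposition~2.2.4]{BvdB03}. Taking successive cones of approximations by direct sums of shifts of $G$, we obtain maps of Gorenstein projective modules
\begin{equation*}
M=N_0\to N_1\to\cdots\to N_\ell
\end{equation*}
that are $G$-ghost in $\mathsf{S}$ and have non-zero composition in $\mathsf{S}$. Set $L_j=\Sigma^{(j+1)b}\Omega^{(j+1)b}N_j$. The compositions
\begin{equation*}
L_{j-1}\to\Sigma^{jb}\Omega^{jb}N_j\xrightarrow{\eta}L_j
\end{equation*}
are $G$-ghost in $\D(R)$, and the resulting map $M\xrightarrow{\eta}L_0\to L_\ell$ is non-zero.

Choose $s>(\ell+1)b$ and an exact triangle $F\to M\to\Sigma^s\Omega^sM\to\Sigma F$ with $F$ perfect. Since $F$ vanishes in $\mathsf{S}$, the map $F\to M\to L_0$ is $G$-ghost. Since $\Hom_{\D(R)}(\Sigma^s\Omega^sM,L_\ell)=0$, the composition $F\to L_\ell$ is non-zero. So it is a non-zero $(\ell+1)$-fold $G$-ghost map. This contradicts $F\in\thick^{\ell+1}(G)$, and hence $\Dsg(R)=\thick^\ell(G)$.
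\end{proof}

\end{document}
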